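# The Holonomy of Optimal Mass Transport: How Many Maps Suffice?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abdelgalil and Georgiou showed that the holonomy of optimal mass transport (OMT) is as large as possible, first for Gaussian distributions and recently on closed Riemannian manifolds, where every diffeomorphism isotopic to the identity is a finite composition of OMT maps. They asked whether the number of factors is uniformly bounded. We show that the answer depends on the topology. There is no bound on surfaces, or when the fundamental group is infinite. There is a bound when the fundamental group is finite and the dimension is at least four, and on the three-sphere and all lens spaces. Only three-manifolds with finite non-cyclic fundamental group remain undecided. In $\mathbb R^n$, $n\ge3$, every orientation-preserving diffeomorphism agrees on any compact set with a composition of $N(n)$ gradients of convex functions.

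## 1. Introduction

Monge's problem, to move one distribution of mass onto another at least cost, took its modern form when Brenier showed that the optimal map for quadratic cost is the gradient of a convex function [6]. McCann extended this to Riemannian manifolds [12], and Otto supplied a geometric setting [14]. Diffeomorphisms form a principal bundle over probability densities, gradient vector fields define a connection, and parallel transport along a Wasserstein geodesic is composition with an OMT map. An ensemble steered around a polygon of densities generally returns with its particles rearranged. The rearrangement is the *holonomy* of the polygon.

Abdelgalil and Georgiou introduced this holonomy in [1], for Gaussian densities and linear maps. They proved that any two points of $\mathrm{GL}^+(n)$ are joined by a horizontal curve, so that the holonomy group is the entire structure group. In that setting there is also a uniform bound: by Ballantine's theorem, every real matrix of positive determinant is a product of five positive definite ones [4]. The same authors then turned to nonlinear maps, proving density in [2] and exact factorization in [3].

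To state the last result, let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, with distance $d$ and normalized volume $\mu$. Everything is smooth. For a manifold $W$ without boundary, let $G(W)$ be the group of time-one maps of compactly supported isotopies from the identity. Thus $G(M)=\mathrm{Diff}_0(M)$. An *OMT map* is a diffeomorphism $f=\exp(\nabla\phi)$ whose smooth potential is $\frac12d^2$-convex, that is,
$$
\phi(x')+\tfrac12d(x',f(x))^2\ \ge\ \phi(x)+\tfrac12|\nabla\phi(x)|^2\qquad\text{for all }x,x'\in M. \tag{1}
$$
Let $\ell(f)$ be the least number of OMT maps whose composition is $f$.

**Theorem A** ([3, Theorem 1]). *There are an integer $r$ and a $C^\infty$-neighborhood of the identity in $G(M)$ on which $\ell\le r$.*

Hence $\ell$ is finite on $G(M)$. The following is left open in [3].

**Problem 1.** Is $\ell$ bounded on all of $G(M)$?

Our main result answers this for every $M$ outside one family of three-manifolds.

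**Theorem 1.**

(a) *If $n=2$ or $\pi_1(M)$ is infinite, then $\ell$ is unbounded, even on the elements of $G(M)$ that preserve $\mu$.*

(b) *If $n\ge4$ and $\pi_1(M)$ is finite, or if $n=3$ and $\pi_1(M)$ is finite cyclic, then $\ell$ is bounded on $G(M)$.*

Part (b) uses Theorem A, but its main ingredient is a statement about $\mathbb R^n$. Call a compactly supported diffeomorphism of $\mathbb R^n$ *$k$-axial* if it changes only the $k$th coordinate, and *axial* if it is $k$-axial for some $k$.

**Theorem 2.** *For $n\ge3$, every element of $G(\mathbb R^n)$ is a composition of at most $C(n)$ axial maps.*

Factorization into such maps, without a bound, is known; see Teshima et al. [17]. We borrow a commutator identity from Burago, Ivanov and Polterovich [7], and fragmentation theorems from them and from Tsuboi [18, 19]. Those results concern conjugation-invariant norms. The length $\ell$ is not conjugation-invariant, and most of our work goes into controlling the conjugating maps. Fragmentation with respect to a fixed cover, which is closer to $\ell$, was studied by Mann and Rosendal [11] for homeomorphisms and by Bauer and Maor [5] for diffeomorphisms. Both prove that it is bounded on spheres. Rosendal [16] records the case of other manifolds with finite fundamental group as open for homeomorphisms.

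Section 2 collects standard facts and proves Theorem 1(a). Section 3 proves Theorem 2. Section 4 relates axial maps to OMT maps and proves Theorem 1(b). Section 5 draws the consequences for transportation cycles and Brenier maps, and Section 6 is an epilogue.

## 2. Transport in the group of diffeomorphisms

### 2.1 Standard facts

The inverse of an OMT map is an OMT map [3, Section 2], so $\ell(f^{-1})=\ell(f)$. Taking $x'=x$ in (1) shows that the tracks of $f_t=\exp(t\nabla\phi)$, $0\le t\le1$, are minimizing geodesics. Mather's shortening lemma [20, Corollary 8.2] gives $d(x,x')\le C_t\,d(f_t(x),f_t(x'))$ for $0<t<1$, so every $f_t$ is a diffeomorphism. A factorization into $N$ OMT maps therefore yields an isotopy whose tracks consist of $N$ geodesic segments, each of length at most $D=\operatorname{diam}M$.

We use general position and two classical theorems [10].

**(E)** *Isotopy extension.* The velocity of an isotopy of embeddings of a compact manifold extends to a compactly supported time-dependent vector field, whose flow realizes the isotopy. The support can be kept near the tracks of the points that move. If the velocity is parallel to a coordinate axis, or tangent to the levels of a height function, the extension can be chosen likewise. The same holds for isotopies of germs along a compact set.

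**(D)** *Disc theorem.* Two embeddings of a closed $n$-cube in a connected $n$-manifold $W$, equally oriented if $W$ is orientable, differ by an element of $G(W)$. The same holds for finitely many disjoint cubes.

A *chart* is the interior of an embedded closed cube, identified with $\mathbb R^n$ one coordinate at a time.

Finiteness of the fundamental group enters through an elementary case of the bounded-width homotopies of Calder and Siegel [8].

**Lemma 1.** *Let $X$ be a closed connected Riemannian manifold with finite fundamental group, $x_0\in X$, and $\varepsilon>0$. There is $m$ such that every smooth path $\gamma$ in $X$ is the last of smooth paths $\gamma_0\equiv x_0,\gamma_1,\dots,\gamma_m=\gamma$ with $\sup_t d(\gamma_{i-1}(t),\gamma_i(t))<\varepsilon$.*

*Proof.* Passing to the compact universal cover, we may assume that $X$ is simply connected. Fix a triangulation so fine that every path is within $\varepsilon/4$ of a continuous path in the $1$-skeleton. Fix a homotopy from the inclusion of this skeleton to the constant $x_0$. It is uniformly continuous, so sampling it at a fixed number of times gives the required paths, after smoothing. ∎

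### 2.2 Obstructions: proof of Theorem 1(a)

*Infinite fundamental group.* We argue as in [11]. If $\ell(f)=N$, some lift of $f$ to the universal cover moves points by at most $ND$. Deck transformations are isometries, so every lift satisfies
$$d(\tilde f(\tilde p),\tilde f(\tilde q))\le d(\tilde p,\tilde q)+2ND.$$
Fix $p\ne q$ in $M$. Since $n\ge2$, a $\mu$-preserving isotopy can keep $p$ fixed and carry $q$ around a loop in any given class of $\pi_1(M)$. This makes the left side arbitrarily large.

*The remaining surfaces.* We use a winding number in the spirit of Gambaudo and Ghys [9]. Identify the universal cover with the Riemann sphere. On the connected set where $\{z_1,z_2\}\cap\{z_3,z_4\}=\emptyset$, consider the cross-ratio
$$\chi=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}\in\mathbb C\setminus\{0\}.$$
Lift an isotopy from the identity to $f$, and let $w(z_1,\dots,z_4)$ be the change of $\arg\chi$ along it. The function $w$ is continuous, vanishes when $z_1=z_2$, and is determined modulo $2\pi$ by $f$. So it depends only on $f$.

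We claim that $|w|\le C\ell(f)$. Cut each geodesic stage into a fixed number of short time intervals. On each interval, after a rotation of the sphere, the four tracks stay in a fixed bounded part of $\mathbb C$. By the geodesic equation, each nonvanishing difference $\xi=z_i-z_j$ occurring in $\chi$ satisfies $|\ddot\xi|\le C(|\xi|+|\dot\xi|)$.

If the intervals are short enough, Gronwall's inequality keeps $(\xi,\dot\xi)$ within $\frac14(|\xi|+|\dot\xi|)$ of its initial value. Hence either $\xi$ or $\dot\xi$ stays in an open half-plane. In the second case $\xi$ meets a certain line through $0$ at most once. In both cases $\arg\xi$ changes by at most $2\pi$, which proves the claim.

Now take a small coordinate disc in which $\mu$ is Euclidean area. Let $f_k$ rotate its concentric circles by angles that decrease from $2\pi k$ near the center to $0$ near the boundary. This map preserves $\mu$. Take $z_3$ to be the center of a lifted disc, $z_1$ close to it, and $z_2,z_4$ outside the lifted discs. Then $|w|=2\pi k$, so $\ell(f_k)\to\infty$. ∎

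## 3. Differential geometry of axial transport

In this section $n\ge3$. We call a map *short* if it is a product of axial maps whose number is bounded in terms of $n$ alone.

### 3.1 Axial maps and thin tubes

If $A$ is $k$-axial and $\lambda:\mathbb R^n\to[0,1]$ is independent of $x_k$, then
$$A_\lambda=\mathrm{id}+\lambda\,(A-\mathrm{id})\tag{2}$$
is $k$-axial and supported in $\operatorname{supp}A$. In particular, $A$ is isotopic to the identity within its support.

**Lemma 2.** *A smooth map $f$ of $\mathbb R^n$ that is the identity off a compact set and satisfies $Df+Df^\intercal>0$ is a product of $n$ axial maps supported in $\operatorname{supp}f$.*

*Proof.* The map $g_k=(f_1,\dots,f_k,x_{k+1},\dots,x_n)$ is proper, and its Jacobian is a principal minor of $Df$, hence positive. So $g_k$ is a diffeomorphism, and $g_kg_{k-1}^{-1}$ is $k$-axial. ∎

The lemma applies when $\|Df-I\|<1$. It also applies to compactly supported radial diffeomorphisms $x\mapsto\sigma(|x|)x/|x|$.

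Call an axial map *$\delta$-local* if it is a product of axial maps in one direction whose supports are disjoint and have diameter at most $\delta$. We call these factors its *pieces*. A *$k$-system* is a finite union of disjoint segments parallel to $e_k$.

**Lemma 3.** *Let $A$ be $k$-axial. There is a compact set $K$ such that, for each $\delta\in(0,1)$, $A$ is a product of $2^{n-1}$ maps $A'$ with the following property. There is a $k$-system $\Gamma$ such that, for every neighborhood $V$ of $\Gamma$,*
$$A'=S^{-1}BS,$$
*where $B$ is $k$-axial and supported in $V$, and $S$ is a product of at most $n2^n$ $\delta$-local maps supported in $K$.*

*Proof.* Let $k=1$, $\operatorname{supp}A\subset[-R,R]^n$, and $\eta=\delta/2n$. For each $c\in\{0,1\}^{n-1}$, the cubes of half-side $3\eta/4$ centered at $\eta(2\mathbb Z^{n-1}+c)$ are disjoint. The interiors of these $2^{n-1}$ families cover $\mathbb R^{n-1}$. Let $\lambda_i$ be the partial sums of a partition of unity subordinate to the families.

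Then $A$ is the product of the maps $A'=A_{\lambda_i}A_{\lambda_{i-1}}^{-1}$. Each is supported in the part of $\operatorname{supp}A$ that lies over one family. Let $\Gamma$ consist of the segments $[-R,R]\times\{y\}$, where $y$ is the center of a cube of that family meeting $[-R,R]^{n-1}$.

For $j\ge2$, choose a diffeomorphism $\sigma_j$ of $\mathbb R$ supported in the intervals of radius $0.9\eta$ about the $j$th coordinates of these centers. Let it squeeze the concentric intervals of radius $3\eta/4$ toward their midpoints. Let $S_j$ replace $x_j$ by $x_j+\chi\,(\sigma_j(x_j)-x_j)$, where $\chi$ is a fixed cutoff in the other coordinates, equal to $1$ on $[-R-2,R+2]^{n-1}$.

The product $S=S_2\cdots S_n$ acts coordinatewise near $\operatorname{supp}A$. Hence $B=SA'S^{-1}$ is $1$-axial, and it is supported in $V$ if the squeezing is strong enough. Finally, split each $S_j$ as we split $A$. The factors are supported in disjoint unions of boxes with sides less than $2\eta$, so they are $\delta$-local. ∎

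**Lemma 4.** *Given $h\in G(\mathbb R^n)$ and a compact set $K$, there is $\delta>0$ such that $hSh^{-1}$ is short for every $\delta$-local $S$ supported in $K$.*

*Proof.* For $y\in h(K)$ and $\rho>0$, put $L=Dh^{-1}(y)$ and use the coordinate $\xi=(x-y)/\rho$. As $\rho\to0$, the map
$$\psi(\xi)=\rho^{-1}L^{-1}\big(h^{-1}(y+\rho\xi)-h^{-1}(y)\big)$$
tends to the identity in $C^1$ on $|\xi|\le2$, uniformly in $y$. Fix $\rho$ small. We choose three short maps, all of whose factors are supported in $|\xi|<2$.

- Let $g_1$ be a cutoff of $\psi$ that equals $\psi$ on $|\xi|\le1$ and is $C^1$-close to the identity.
- Let $g_3$ equal $L$ near $0$. It exists by (E), since Gaussian elimination writes $L$ as a bounded product of matrices that have positive determinant and differ from $I$ in one row.
- Let $g_2$ be radial, and on $|\xi|\le3/2$ a linear contraction into the region where $g_3=L$.

On the ball $B(y,\rho)$, the map $g=g_3g_2g_1$ equals $h^{-1}$ followed by a homothety and a translation. Suppose $S'$ is axial and $hS'h^{-1}$ is supported in this ball. Then $g\,hS'h^{-1}g^{-1}$ is axial, so $hS'h^{-1}$ is a bounded product of axial maps supported in $B(y,2\rho)$.

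Take a maximal $\rho/2$-separated subset of $h(K)$. Color it with a number of colors depending only on $n$, so that balls $B(y,2\rho)$ of the same color are disjoint. For small $\delta$, the image under $h$ of the support of each piece of $S$ lies in some $B(y,\rho)$. Group the pieces by these balls. Factorizations in disjoint balls can be carried out simultaneously, after inserting identities so that their directions match. So each color contributes a short map. ∎

### 3.2 Straightening arcs

An *arc system* is an embedding $\gamma:J\to\mathbb R^n$, where $J\subset(0,\infty)$ is a finite union of disjoint compact intervals. It is *straightenable* if $g\gamma(t)=te_1$ for some short $g$. The next proof removes twisting about an arc by a version of the belt trick.

**Lemma 5.** *If $h\in G(\mathbb R^n)$ and both $\gamma$ and $h\gamma$ are straightenable, then $h$ agrees near $\gamma(J)$ with a short map.*

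*Proof.* Composing with short maps on both sides, we may assume that $h$ fixes $Je_1$ pointwise. The matrices $F(t)=Dh(te_1)$ have positive determinant and fix $e_1$. Such matrices form a connected set, so $F$ extends to a compact interval in $(0,\infty)$ with $J$ in its interior. Write $F=\Omega\Delta$, where $\Omega\in\mathrm{SO}(n)$ and $\Delta$ is upper triangular with positive diagonal. Both factors fix $e_1$.

We have $\Delta=E_n\cdots E_1$, where $E_i$ is $I$ with its $i$th row replaced by that of $\Delta$. The germ $x\mapsto E_i(x_1)x$ fixes the axis and has derivative $E_i$ there. Linear interpolation and (E) extend it to an $i$-axial map. So $\Delta$ is the derivative along $Je_1$ of a short map that fixes $Je_1$.

The map $\rho_\Omega(x)=\Omega(|x|)x$ also fixes the axis, with derivative $\Omega$. By Lemma 1 for $\mathrm{SO}(n)$, the path $\Omega$ is a bounded product of paths $\Omega_i$ with $\|\Omega_i-I\|\le1/4$. Extend each $\Omega_i$ to $(0,\infty)$, keeping this bound, so that it equals $I$ off a compact interval. Then $\rho_\Omega=\prod\rho_{\Omega_i}$ near $Je_1$.

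Conjugation by a radial map replaces $\Omega_i$ by $\Omega_i\circ\sigma$. Choose $\sigma$ so that $\sigma^{-1}$ has a very large logarithmic derivative where $\Omega_i$ varies. Then $t\|(\Omega_i\circ\sigma)'(t)\|\le1/4$, and hence $\|D\rho_{\Omega_i\circ\sigma}-I\|\le1/2$. By Lemma 2, each $\rho_{\Omega_i}$ is short.

We have found a short $g$ such that $g^{-1}h$ agrees with the identity to first order along $Je_1$. Cutting off $g^{-1}h-\mathrm{id}$ in a thin neighborhood gives a map that is $C^1$-close to the identity and equals $g^{-1}h$ near $Je_1$. That map is short by Lemma 2. ∎

Arcs in dimension three may be knotted. The next lemma uses a free end to undo the knotting. On a product $\Sigma\times\mathbb R$, call an element of $G(\Sigma\times\mathbb R)$ *vertical* if it preserves the first coordinate, and *level-preserving* if it preserves the second, the *height*. An embedded arc $(w,z)$ is *generic* if $w$ is an immersion that is injective except at finitely many interior parameters.

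**Lemma 6.** *Let $\Sigma$ be connected, without boundary, and of dimension at least two. Let $\gamma=(w,z)$ be a generic arc in $\Sigma\times\mathbb R$, and let $w^*$ be any embedding of its parameter interval in $\Sigma$. There are a vertical map $v$, a level-preserving map $h$, and a function $\zeta$ such that $v\gamma=h\circ(w^*,\zeta)$.*

*Proof.* Subdivide the interval by $t_0<\dots<t_m$ so that each exceptional parameter lies inside its own subinterval. Take $R>\max|z|$. Choose $\zeta$ with $\zeta(t_i)=(-1)^i(R+i)$, with $\dot\zeta\neq0$ except at $t_1,\dots,t_{m-1}$, and with $\zeta=z$ at the exceptional parameters. Thus $\zeta$ oscillates with increasing amplitude. Linear interpolation from $z$ to $\zeta$ passes through embeddings, so (E) provides $v$.

It remains to show that two embedded arcs $\alpha,\beta$ with height $\zeta$ differ by a level-preserving map. By (E), we can make them agree near $t_m$, where $\zeta$ is monotone. Suppose that they agree on $[\tau,t_m]$, where $t_{k-1}<\tau<t_k$. We extend the agreement past $t_{k-1}$, or up to $t_0$ if $k=1$.

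Fix $\tau'\in(\tau,t_k)$. Choose $b<R+k$ with $|\zeta|<b$ on $[t_{k-1},\tau']$. Over the heights $[-b,b]$, the common part $\alpha([t_k,t_m])$ consists of finitely many disjoint graphs. By (E), their complement is identified with $\Sigma'\times[-b,b]$, preserving heights, where $\Sigma'$ is $\Sigma$ minus finitely many points.

On an interval that starts slightly before $t_{k-1}$ (at $t_0$ if $k=1$) and ends at $\tau'$, the two arcs become paths in $\Sigma'$. These paths are homotopic through paths fixed near $\tau'$, since both can be retracted along themselves into their common part. If $k>1$, we perturb the homotopy so that the derivative at $t_{k-1}$ never vanishes. This is possible because $\dim\Sigma'\ge2$.

Restore the height $\zeta$ and the common remainder. We obtain a family of immersions on $[t_{k-1},t_m]$. They are injective, since $\zeta$ is injective on $[t_{k-1},t_k]$ and the moving part avoids $\alpha([t_k,t_m])$. If $k>1$, by compactness they remain embeddings on a slightly larger interval. Now (E) gives a level-preserving map carrying $\alpha$ to $\beta$ on that interval. Apply this map to all of $\alpha$, which does not change its height, and continue by downward induction on $k$. ∎

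### 3.3 Proof of Theorem 2

View $\mathbb R^n$ as $\mathbb R^{n-1}\times\mathbb R$, with height $x_n$. An arc system is *monotone* if its height is an embedding of $J$, and *horizontal* if its height is locally constant.

*Step 1: monotone and horizontal systems are straightenable.* For a monotone system, change $x_1$ linearly to $t$, and then change each other coordinate linearly to $0$. Each stage passes through embeddings and is realized by one axial map, by (E). A horizontal system becomes monotone when we add $\varepsilon t$ to its height, with $\varepsilon$ small. This costs one vertical map.

*Step 2: a criterion.* Fix $h\in G(\mathbb R^n)$ and $k$. Suppose that, for every $k$-system $\Gamma$, the map $h$ agrees with a short map $g$ on a neighborhood $V$ of $\Gamma$. Then $hAh^{-1}$ is short for every $k$-axial $A$. Indeed, apply Lemma 3 with $\delta$ from Lemma 4. Since $hBh^{-1}=gBg^{-1}$ when $B$ is supported in $V$,
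$$hA'h^{-1}=(hSh^{-1})^{-1}\,(gBg^{-1})\,(hSh^{-1})$$
is short.

*Step 3: a level-preserving $h$ agrees on any compact set $K$ with a short map.* For $k<n$, a $k$-system and its image under $h$ are horizontal. By Step 1, Lemma 5 and Step 2, $hAh^{-1}$ is short for every $k$-axial $A$ with $k<n$.

Let $K\subset[-R,R]^n$. The segment $\{0\}\times[-R,R]$ and its image under $h$ are monotone. So $h$ agrees with a short map $g$ on a neighborhood $V$ of this segment. A product $S$ of $n-1$ axial maps, in directions $k<n$, carries $K$ into $V$. On $K$ we have $h=(hS^{-1}h^{-1})\,gS$, and the right side is short.

*Step 4: every arc system is straightenable.* By general position, extend it to a single embedded arc. Make that arc generic by a map $C^1$-close to the identity. Apply Lemma 6 with $w^*(t)=te_1$, and replace $h$ along the arc $(w^*,\zeta)$ by a short map, using Step 3. One more vertical map straightens $(w^*,\zeta)$.

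By Lemma 5 and Step 2, it follows that $hAh^{-1}$ is short for *every* $h\in G(\mathbb R^n)$ and every axial $A$.

*Step 5: a commutator.* This step uses the identity of [7, Section 2.2]. Let $f\in G(\mathbb R^n)$. After rescaling and translating, an isotopy from the identity to $f$ is supported in $(0,1)^n$. Choose maps $f=f_0,f_1,\dots,f_m=\mathrm{id}$ along it with $\|D(f_if_{i-1}^{-1})-I\|<1$. Let $T$ be $1$-axial and equal to translation by $e_1$ on $[0,m+1]\times[0,1]^{n-1}$. For $h=\prod_{i=0}^{m-1}T^if_iT^{-i}$, disjointness of supports gives
$$(hTh^{-1})\,T^{-1}=f\cdot\prod_{i=1}^mT^i(f_if_{i-1}^{-1})T^{-i}.$$
The left side is short by Step 4. The last product is short by Lemma 2. Hence $f$ is short. ∎

## 4. Transport on closed manifolds

Here $n\geq3$. A family of maps is *bounded* if $\ell$ is bounded on it. In Sections 4.2 and 4.3, all bounds depend on $M$ alone.

### 4.1 Axial maps as products of OMT maps

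**Proposition 1.** *For each chart $U\subset M$, the group $G(U)$ is bounded.*

*Proof.* By Theorem 2 it suffices to treat the axial maps of $U$. Fix $p\in M$ and $b>0$ with $16b$ below the injectivity radius. Put $s=d(p,\cdot)-8b$, and use polar coordinates $(\theta,s)$ on the shell $|s|<8b$. There the metric is $ds^2+g_s$.

For each $k$, by (D), a fixed element of $G(M)$ carries $U$ into $\{|s|<b\}$ and takes $k$th coordinate lines to radial segments. So it suffices to bound the diffeomorphisms
$$A(\theta,s)=(\theta,\ s+u(\theta,s))$$
supported in $\{|s|<b\}$. For any map of this form supported in the shell, define its *mean* as $m_A(\theta)=\int u(\theta,s)\,ds$.

*Radial maps.* If $u$ is independent of $\theta$, then $A$ is an OMT map. Indeed, take $\phi=\Phi(s)$ with $\Phi'=u$, extended by constants. The function $s'\mapsto\Phi(s')+\frac12(s'-s-u(s))^2$ has derivative $(s'+u(s'))-(s+u(s))$, so it is least at $s'=s$. Since $s$ is $1$-Lipschitz on $M$, (1) follows.

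*Maps of mean zero.* Suppose that $m_A=0$ and that $A$ is supported in $\{|s|<5b\}$. Then $\psi=\int_{-\infty}^su$ is also supported there. Put
$$\psi_\varepsilon(\theta,s)=\varepsilon^2\psi(\theta,s/\varepsilon),\qquad E_\varepsilon=\exp(\nabla\psi_\varepsilon).$$
Let $S_\varepsilon$ be a radial map equal to $s\mapsto\varepsilon s$ on $|s|\le6b$. For these $s$,
$$E_\varepsilon(\theta,\varepsilon s)=\big(\theta+O(\varepsilon^2),\ \varepsilon s+\varepsilon u(\theta,s)+O(\varepsilon^2)\big),$$
where the remainders are $\varepsilon^2$ times smooth functions of $(\theta,s,\varepsilon)$. Thus $S_\varepsilon^{-1}E_\varepsilon S_\varepsilon\to A$ in $C^\infty$. In particular, $E_\varepsilon$ is a diffeomorphism for small $\varepsilon$.

To check (1), put $2\eta=\min(1+\partial_su)>0$. We have $\psi_\varepsilon=O(\varepsilon^2)$ and $\nabla\psi_\varepsilon=O(\varepsilon)$. Also, the Hessian of $\psi_\varepsilon$ is $(\partial_su)\,ds^2+O(\varepsilon)$, so its eigenvalues are at least $-1+\eta$ for small $\varepsilon$.

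For $y=E_\varepsilon(x)$, the function $\psi_\varepsilon+\frac12d(\cdot,y)^2$ is therefore convex on a convex ball $B(y,\rho)$, with $\rho$ independent of $\varepsilon$ and $x$. It has a critical point at $x$, where its value is $O(\varepsilon^2)$. Outside the ball it is at least $\rho^2/2-O(\varepsilon^2)$. So (1) holds for small $\varepsilon$. Theorem A now gives $\ell(A)\le r+3$.

*General maps.* Let $A$ be supported in $\{|s|<b\}$. Let $A_{c,\lambda}$ have displacement $\lambda u(\theta,(s-c)/\lambda)$, so that its mean is $\lambda^2m_A$. Means add for disjoint supports and change sign under inversion. Put
$$B=A_{3b,1}\,A_{-3b,1}^{-1},\qquad B'=A_{3b,1}\,A_{-3b,\sqrt2}^{-1}.$$
Then $B$ and $AB'$ have mean zero and are supported in $\{|s|<5b\}$, while $B'$ is conjugate to $B$ by a radial map. Hence $\ell(A)\le2(r+3)+2$. ∎

### 4.2 Engulfing arcs

Proposition 1 gives a bound that depends on the chart. We now remove this dependence. Fix charts $U_1,\dots,U_q$ covering $M$. Say that a compact set is *engulfed* if a map of bounded length carries it into $U_1$. By (D), the closure of any one fixed chart is engulfed.

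**Lemma 7.** *Suppose that all $k$-systems of a chart $U$ are engulfed. Then the $k$-axial maps of $U$ are bounded, with a bound that depends on $U$ only through the engulfing bound.*

*Proof.* Apply Lemma 3 in $U$. For small $\delta$, each piece of a $\delta$-local map supported in $K$ belongs to some $G(U_j)$. Grouping the pieces writes that map as a product of $q$ elements of the groups $G(U_j)$. So $S$ is bounded, by Proposition 1. If $g$ engulfs $\Gamma$, choose $V$ with $g(V)\subset U_1$. Then $gBg^{-1}\in G(U_1)$, so $B$ is bounded too. ∎

**Lemma 8.** *Under the hypotheses of Theorem 1(b), all finite unions of disjoint embedded arcs in $M$ are engulfed.*

*Proof.* By general position it suffices to treat one embedded arc $\gamma:[0,1]\to M$.

*The case $n\ge4$.* Let $\mathcal E_m$ be the set of smooth paths that are uniform limits of arcs $g\gamma$, with $g$ a product of $m$ elements of the groups $G(U_j)$.

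Let $\beta\in\mathcal E_m$. Suppose that $\beta'$ agrees with $\beta$ off a compact subset of a relatively open set $O\subset[0,1]$, and that $\beta(O)\cup\beta'(O)\subset U_j$. When $g\gamma$ is close to $\beta$, the formula $g\gamma+s(\beta'-\beta)$ defines a homotopy in the coordinates of $U_j$, stationary elsewhere. Since $n\ge4$, a small perturbation makes it an isotopy of embeddings that moves points only within $U_j$. By (E), $\beta'\in\mathcal E_{m+1}$.

Choose $\varepsilon$ below the injectivity radius so that every closed $\varepsilon$-ball lies in some $U_j$. Suppose that $\beta'=\exp_\beta v$ with $|v|<\varepsilon$. Let $\lambda_j$ be the partial sums of a partition of unity subordinate to the sets $\{t:\overline B(\beta(t),\varepsilon)\subset U_j\}$. The paths $\exp_\beta(\lambda_jv)$ lead from $\beta$ to $\beta'$ in $q$ steps of the preceding kind. By Lemma 1, a constant path in $U_1$ therefore belongs to $\mathcal E_m$, with $m$ independent of $\gamma$. Proposition 1 finishes this case.

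*The case $n=3$.* By Perelman's theorem [13], $M$ is $S^3$ or a lens space. It is thus a union of two solid tori, whose meridians $m_1,m_2\in\mathbb Z^2$ are linearly independent on the common torus $T^2$. Fix a closed collar of this torus, identify its interior with $T^2\times\mathbb R$, and enlarge both solid tori to contain it. The following maps are bounded, because each splits into a fixed number of maps in fixed charts.

1. Vertical maps of $T^2\times\mathbb R$. Use (2), with a partition of unity on $T^2$.
2. Maps that are radial in the meridian discs of either solid torus. Use a partition of unity in the longitude.
3. Twists $(w,z)\mapsto(w+c(z)m_i,z)$, where $c$ has compact support. These rotate concentric circles in the meridian discs of the $i$th solid torus. Multiply the angle of rotation by a partition of unity in the longitude.

Consider a monotone arc system in $T^2\times\mathbb R$. Its first coordinate lifts to $\mathbb R^2$ and extends to a compactly supported function of the height. Since $m_1,m_2$ span $\mathbb R^2$, two twists carry the system into $\{0\}\times\mathbb R$, which lies in a fixed chart. So monotone systems are engulfed. Horizontal systems are also engulfed, since a vertical map makes them monotone.

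Fix a chart $U_0=D_0\times\mathbb R$, where $D_0\subset T^2$ is a coordinate square, and let $h$ be any level-preserving map. By Lemma 7, the axial maps of the chart $h(U_0)$ in its two horizontal directions are bounded, uniformly in $h$. Two such maps compress any compact subset of $h(U_0)$ into an arbitrarily small neighborhood of a segment in the third direction. That segment is monotone. Hence every compact subset of $h(U_0)$ is engulfed.

Finally, perturb $\gamma$ off the two core circles, move it into the collar by maps of type 2, and perturb it to be generic. The perturbations are bounded by Theorem A. By Lemma 6, a vertical map then carries the arc into some $h(U_0)$. ∎

Theorem 2 and Lemmas 7 and 8 give the following.

**Proposition 2.** *Under the hypotheses of Theorem 1(b), the union of the groups $G(U)$, over all charts $U\subset M$, is bounded.*

### 4.3 Fragmentation, and proof of Theorem 1(b)

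Theorem 1(b) follows at once from Proposition 2 and the next statement.

**Proposition 3.** *If $n\ge3$, there is $N$ such that every element of $G(M)$ is a product of at most $N$ maps, each belonging to $G(U)$ for some chart $U$.*

For $n\ne4$ this is known. Tsuboi proved that every element of $G(M)$ is a product of a bounded number of conjugates of $g^{\pm1}$, for any given $g\neq\mathrm{id}$ [18, 19]. It suffices to take $g\in G(U)$. See also [7] for $n=3$. In dimension four, Tsuboi's theorem requires a handle decomposition without $2$-handles. We remove that restriction by performing all finger moves before all Whitney moves, an ordering familiar from Quinn's work [15].

*Proof for $n=4$.* A *ball map* is an element of $G(U)$, where $U$ is a finite disjoint union of copies of $\mathbb R^4$. By (D), in a connected manifold each ball map lies in the group of a single chart.

Take a handle decomposition of $M$ with one $0$-handle. Let $W_k$ be the interior of the union of the handles of index at most $k$. We show by induction that every element of $G(W_k)$ is a bounded product of ball maps.

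For $k=1$ we use [7, Theorem 1.17 and the preceding discussion]. It states that every conjugation-invariant norm on $G(W)$ is bounded if $W$ has an exhausting Morse function with finitely many critical points, all of index less than $\frac12\dim W$. The least number of ball maps in a factorization is such a norm.

Let $W=W_k$ with $k\ge2$. Let $Q$ be the union of the open cocores of the $k$-handles, and let $P$ be a disjoint parallel copy. Both are properly embedded and have dimension $4-k$, and $W\setminus P\cong W\setminus Q\cong W_{k-1}$. Let $G_Q$ be the group of time-one maps of compactly supported isotopies preserving $Q$. Define $G_P$ likewise.

Cut off the generating field of such an isotopy in a tubular neighborhood of $Q$. This writes each element of $G_Q$ as a ball map times an element of $G(W\setminus Q)$. By induction, the elements of $G_Q$ and $G_P$ are bounded products of ball maps.

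Call $g\in G(W)$ *good* if $gP$ is transverse to $Q$, and put $[g]=G_Q\,g\,G_P$. Let $f\in G(W)$. After composing with a ball map supported near $Q$, we may assume that $f$ is good.

*Step 1: $[g_t]$ is constant along a path of good maps.* Let $X_t$ generate the path. By transversality and a partition of unity, there is a compactly supported field $Y_t$ tangent to $Q$ such that $Y_t-X_t$ is tangent to $g_tP$. Its flow $a_t$ preserves $Q$, and $g_0^{-1}a_t^{-1}g_t$ preserves $P$. This proves the claim.

For $k=3,4$, a generic isotopy from the identity to $f$ keeps $P$ disjoint from $Q$. So $f\in G_QG_P$, and we are done. From now on $k=2$.

*Step 2: boxes and moves.* A *box* for $g$ is a coordinate cube $[-1,1]^4$ on a neighborhood of which
$$Q=\{u=v=0\},\qquad gP=\{y=0,\ v=F(x,u)\},\qquad |F|<1.$$
It is *clean* if it does not meet $gP\cap Q$. A *move* at a good $g$ is a map $\tau\in G(\operatorname{int}C)$ such that $\tau g$ is good. Here $C$ is a finite disjoint union of clean boxes for $g$ that are also boxes for $\tau g$. We then write $[g]\preceq[\tau g]$. Conjugating $\tau$ by elements of $G_Q$ shows that this relation does not depend on the representative $g$.

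Let $H$ be the group of time-one maps of compactly supported isotopies preserving both $gP$ and $Q$. Conjugating a move at $g$ by an element of $H$ does not change $[\tau g]$. We claim that if $C$ is a disjoint union of clean boxes and $C'$ is a disjoint union of boxes, then some element of $H$ moves $C$ off $C'$.

To see this, use on $C'$ and $C$, respectively, the fields
$$-\big(y\partial_y+u\partial_u+\kappa\,uF_u\,\partial_v\big),\qquad-\big(x\partial_x+y\partial_y+u\partial_u+\kappa\,(xF_x+uF_u)\,\partial_v\big),$$
cut off outside the boxes. The function $\kappa$ equals $1$ near $gP$ and $0$ near $v=\pm1$. In the second field it also vanishes near $Q$, which is possible because the boxes are clean. Both fields are tangent to $gP$ and $Q$. Their flows compress $C'$ toward the squares $\Pi=\{y=u=0\}$, and $C$ toward the arcs $\Lambda=\{x=y=u=0\}$.

The set $\Lambda$ avoids $gP\cap Q$ and meets each surface in finitely many points, while $\Pi$ meets each surface in curves. An element of $H$ moves these points off $\Pi$. General position in $W\setminus(gP\cup Q)$ then moves the rest of $\Lambda$ off $\Pi$, since $1+2<4$. Compressing $C$, applying this separation, and undoing the compression of $C'$ proves the claim.

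Two consequences follow. First, two successive moves can be given disjoint boxes and merged into one, so $\preceq$ is transitive. Second, two moves $\tau,\tau'$ at the same $g$ can be given disjoint boxes, and then $[\tau\tau'g]$ lies above both $[\tau g]$ and $[\tau'g]$. Hence *having a common upper bound is an equivalence relation* on good classes.

*Step 3: a generic isotopy.* Choose an isotopy $f_t$ from the identity to $f$ such that $(t,p)\mapsto f_t(p)$ is transverse to $Q$ on $[0,1]\times P$. Arrange also that $t$ is a Morse function, with distinct critical values, on the compact curve that is the preimage of $Q$. By Step 1, the class $[f_t]$ can change only at these values.

At a critical time, relabeled $0$, there is one nontransverse intersection point, and the two tangent planes meet in a line there. Choose coordinates with $Q=\{u=v=0\}$ in which $f_0P$ is tangent to the $(x,u)$-plane. Subtracting a function of $(x,u)$ from $y$ and rescaling gives a box $C$ for $f_0$ that contains no other intersection point.

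Apply the construction of Step 1 away from the tangency. After composing $f_t$ with an isotopy preserving $Q$, the surface $f_tP$ is stationary outside a compact subset of $\operatorname{int}C$, for small $|t|$. Inside $C$ it is a graph over $(x,u)$. A further isotopy, which changes only $y$ and so preserves $Q$, puts this graph in $\{y=0\}$.

Since the critical point is a local extremum of $t$, the box is clean on one side, say at $t=-\varepsilon$. An isotopy supported in $\operatorname{int}C$ that changes only $v$ then follows the graphs up to $t=\varepsilon$. Its endpoint is a move $\tau$ with $\tau f_{-\varepsilon}\in f_\varepsilon G_P$. Thus the classes on the two sides of the critical time are comparable.

By Step 2, $[\mathrm{id}]$ and $[f]$ have a common upper bound. That is, $[\tau]=[\tau'f]$ for two moves $\tau,\tau'$, and so
$$f\in\tau'^{-1}\,G_Q\,\tau\,G_P.$$
Moves are ball maps, so the induction is complete. ∎

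**Remark 1.** Every element of $G(\mathbb R^n)$ is a product of two commutators [7, Theorem 1.18]. So Proposition 3 also shows that $\mathrm{Diff}_0(M)$ is uniformly perfect for every closed connected four-manifold. We know of no earlier proof when $2$-handles are needed. □

## 5. Application: transportation cycles

A factorization $f=f_N\cdots f_1$ into OMT maps determines densities $\mu_i=(f_i\cdots f_1)_\sharp\mu$, joined in succession by McCann geodesics. Parallel transport along this path is composition with $f$, and the path closes exactly when $f$ preserves $\mu$. Theorem 1 therefore has the following form.

**Corollary 1.** *For $M$ as in Theorem 1(b), there is $N$ such that every $\mu$-preserving element of $G(M)$ is the holonomy of a polygon with at most $N$ smooth McCann geodesics as edges. For $M$ as in Theorem 1(a), no such $N$ exists.*

Returning to Euclidean space, the setting of [1], we obtain a nonlinear form of Ballantine's theorem.

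**Corollary 2.** *Let $n\ge3$. Every orientation-preserving diffeomorphism $f$ of $\mathbb R^n$ agrees on any given compact set with a composition of at most $N(n)$ diffeomorphisms that are gradients of smooth convex functions.*

*Proof.* By (D), $f$ agrees on the compact set with some $f_0\in G(\mathbb R^n)$. Conjugation by homotheties and translations preserves gradients of convex functions. So we may assume that the compact set and an isotopy to $f_0$ lie in $(0,\frac12)^n$.

Apply Proposition 1 to this fixed chart of the flat torus $\mathbb R^n/\mathbb Z^n$. Each factor lifts to $\nabla(\frac12|x|^2+\phi)$ with $\phi$ periodic, and (1) gives $I+\nabla^2\phi\ge0$. The composition of the lifts is the periodic extension of $f_0$, up to a translation that can be absorbed in the last factor. ∎

## 6. Epilogue

For linear maps, five transports suffice in every dimension. For diffeomorphisms there are two obstructions to a uniform bound: particles can wind around each other on a surface, and they can travel arbitrarily far in a noncompact universal cover. Theorem 1 shows that in dimensions other than three there is no further obstruction.

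We have not decided Problem 1 for three-manifolds with finite non-cyclic fundamental group, such as the Poincaré sphere. The only missing step is Lemma 8, since the rest of the proof applies to them unchanged. Our bounds are also far from optimal, and the least value of $N(n)$ in Corollary 2 is unknown.

## References

1. M. Abdelgalil and T. T. Georgiou, *The holonomy of optimal mass transport: the Gaussian-linear case*, arXiv:2408.14707.
2. M. Abdelgalil and T. T. Georgiou, *The holonomy of optimal mass transport: the smooth case*, arXiv:2608.15585.
3. M. Abdelgalil and T. T. Georgiou, *A Ballantine-type factorization of diffeomorphisms*, arXiv:2609.06180.
4. C. S. Ballantine, *Products of positive definite matrices III*, J. Algebra 10 (1968).
5. M. Bauer and C. Maor, *Can we run to infinity? The diameter of the diffeomorphism group with respect to right-invariant Sobolev metrics*, arXiv:1910.04834.
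6. Y. Brenier, *Polar factorization and monotone rearrangement of vector-valued functions*, Comm. Pure Appl. Math. 44 (1991).
7. D. Burago, S. Ivanov and L. Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008); arXiv:0710.1412.
8. A. Calder and J. Siegel, *On the width of homotopies*, Topology 19 (1980).
9. J.-M. Gambaudo and É. Ghys, *Commutators and diffeomorphisms of surfaces*, Ergodic Theory Dynam. Systems 24 (2004).
10. M. W. Hirsch, *Differential Topology*, Springer, 1976.
11. K. Mann and C. Rosendal, *Large scale geometry of homeomorphism groups*, arXiv:1607.02106.
12. R. J. McCann, *Polar factorization of maps on Riemannian manifolds*, Geom. Funct. Anal. 11 (2001).
13. J. Morgan and G. Tian, *Ricci Flow and the Poincaré Conjecture*, AMS, 2007.
14. F. Otto, *The geometry of dissipative evolution equations: the porous medium equation*, Comm. Partial Differential Equations 26 (2001).
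15. F. Quinn, *Isotopy of 4-manifolds*, J. Differential Geom. 24 (1986).
16. C. Rosendal, *The geometrisation problem for topological groups*, arXiv:2605.23806.
17. T. Teshima, I. Ishikawa, K. Tojo, K. Oono, M. Ikeda and M. Sugiyama, *Coupling-based invertible neural networks are universal diffeomorphism approximators*, arXiv:2006.11469.
18. T. Tsuboi, *On the uniform simplicity of diffeomorphism groups*, in Differential Geometry, World Scientific, 2009.
19. T. Tsuboi, *On the uniform perfectness of the groups of diffeomorphisms of even-dimensional manifolds*, Comment. Math. Helv. 87 (2012).
20. C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
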